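\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ov}{\overline}

\title{Exponential mixing for rational maps defined over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective manifold, defined over a number field, with one dynamical degree larger than all the others. We prove that $f$ has an equilibrium measure which is exponentially mixing of all orders, at an explicit rate, and that H\"older observables satisfy the central limit theorem. The map need not be invertible or algebraically stable, and nothing is assumed about its indeterminacy set.
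\end{abstract}

\section{Introduction}

Let $X$ be a connected complex projective manifold of dimension $k\geq1$, let $\omega$ be the Fubini--Study form of a projective embedding, and let $f$ be a dominant rational self-map of $X$. For $0\leq q\leq k$, put
$$\deg_q(f^n):=\int_X (f^n)^*(\omega^q)\wedge\omega^{k-q}\quad\mbox{and}\quad d_q:=\lim_{n\to\infty}\deg_q(f^n)^{1/n},$$
where the integral is taken over the set where $f^n$ is regular. The limit exists \cite{DS05} and is called the {\it dynamical degree of order $q$}. The map is {\it cohomologically hyperbolic} if some $d_p$ is strictly larger than all the other $d_q$. Then $p\geq1$, since $d_k\geq1=d_0$.

A conjecture of Guedj \cite{Guedj05,Guedj10} predicts, among other things, that such a map has a canonical mixing measure with no mass on hypersurfaces. We are concerned with the speed of mixing. It is known to be exponential when $p=k$ \cite{DS06}. For $p<k$, exponential mixing was obtained by Dinh for H\'enon maps \cite{Dinh}, by Dinh and Sibony for automorphisms with simple action on cohomology \cite{DS10}, and by Vigny for generic birational maps of $\P^k$ \cite{Vigny}. For these classes, mixing of all orders and the central limit theorem are due to Bianchi--Dinh \cite{BiD1,BiD2} and De Th\'elin--Vigny \cite{DTV}.

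Beyond these classes, mixing measures were constructed on surfaces under energy conditions by Bedford--Diller \cite{BD} and Diller--Dujardin--Guedj \cite{DDG}, see also Diller--Roeder \cite{DR}. Jonsson--Reschke \cite{JR} and Gauthier--Vigny \cite{GV} used heights to verify such conditions for classes of birational maps over number fields. Recently, Luo and Zhou \cite{LZ} obtained the Bernoulli property in any dimension, provided that a suitable measure of maximal entropy exists. As far as we know, no speed of mixing was available for $p<k$ without algebraic stability. We solve the problem for all maps with algebraic coefficients.

\begin{theorem}\label{th_main}
Assume that $X$ and $f$ are defined over a number field and that $d_p>d_q$ for all $q\neq p$. Then, as $l,n\to\infty$, the probability measures
$$\frac{1}{\deg_p(f^{l+n})}\,(f^l)_*\Big[(f^{l+n})^*(\omega^p)\wedge\omega^{k-p}\Big]$$
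converge to an invariant measure $\mu$ with no mass on proper algebraic subsets of $X$. This measure is exponentially mixing of all orders. Namely, let $\max_{q\neq p}d_q<\delta<d_p$, $r\geq2$ and $0<\beta\leq2$. There is a constant $A>0$ such that
$$\Big|\int\Psi\big(f^{n_1}(x),\ldots,f^{n_r}(x)\big)\,d\mu(x)-\langle\mu^{\otimes r},\Psi\rangle\Big|\leq A\|\Psi\|_{\Cc^\beta}(d_p/\delta)^{-\beta\tau/8}$$
for all $\Cc^\beta$ functions $\Psi$ on $X^r$ and all integers $0\leq n_1<\cdots<n_r$, where $\tau:=\min_i(n_{i+1}-n_i)$.
\end{theorem}

We call $\mu$ the {\it equilibrium measure} of $f$. By its definition, it is the usual one when $p=k$ and for the automorphisms in \cite{DS10}. The classical correlations correspond to $r=2$ and $\Psi(x,y)=\varphi(x)\psi(y)$. The exponential rate does not depend on $r$.

\begin{corollary}\label{cor_clt}
Let $f$ and $\mu$ be as above and let $\varphi$ be a real H\"older continuous function with $\langle\mu,\varphi\rangle=0$. Then $n^{-1/2}\sum_{j<n}\varphi\circ f^j$ converges in law, with respect to $\mu$, to the centered Gaussian law of variance
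$$\sigma^2=\langle\mu,\varphi^2\rangle+2\sum_{j\geq1}\langle\mu,(\varphi\circ f^j)\varphi\rangle\geq0.$$
\end{corollary}

In dimension 2, these results cover every dominant map over a number field with $d_1\neq d_2$. This includes the non-invertible maps with $d_1>d_2$. Some of them have a transcendental degree $d_1$ \cite{BDJ} and hence no algebraically stable model.

The proof takes two ideas from Dinh and Sibony \cite{DS10}. The first is to read the correlations on the graph of $f^n$ in $X\times X$, and to study this graph by cutting orbits into pieces which are glued along the diagonal. The second is that a modulus of continuity which deteriorates exponentially under iteration is harmless if it enters the estimates only through its logarithm. In \cite{DS10}, this is applied to H\"older super-potentials, which are not available near indeterminacy points. We apply it to the radius in a Cauchy inequality, at all the places of a number field, see Proposition \ref{prop_key}.

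That proposition is a quantitative form of the equidistribution method of Szpiro--Ullmo--Zhang \cite{SUZ} and Yuan \cite{Yuan}; for a quantitative version in the polarized case, see Yap \cite{Yap}. The method produces an auxiliary section and usually says nothing about the points where it vanishes. Our estimate holds at these points too, with a loss proportional to the vanishing order. It then remains to bound this order along the graphs, which is done in Lemma \ref{lemma_zero}.

The arithmetic hypothesis is essential to the argument, and we prove nothing for maps with transcendental coefficients. We also do not address the parts of Guedj's conjecture on entropy, Lyapunov exponents and the number of periodic points.

\section{Degrees and heights along orbits}\label{section_height}

Fix a field of definition $K\subset\C$ which is a number field containing $\sqrt{-1}$. Let $\ov K$ be its algebraic closure in $\C$. Put $d:=d_p$ and $\theta:=\delta/d<1$. The constants implicit in $\lesssim$ and $\asymp$ do not depend on the times, points or test functions considered.

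In order to have a setting which is stable under products, we let $X$ be embedded in a product $\P$ of projective spaces. Let $H$ be the line bundle $\mathcal O(1,\ldots,1)$ with the Fubini--Study metric, $\omega$ its curvature form and $h\geq0$ the associated absolute logarithmic height. We write $x_j:=f^j(x)$, with the understanding that $f$ is regular at $x_0,\ldots,x_{j-1}$.

Let $X_n$ be the Zariski closure in $X^{n+1}$ of the set of orbits $(x_0,\ldots,x_n)$. It is birational to $X$ through $x_0$. Let $H_j$ and $\omega_j$ be the pull-backs of $H$ and $\omega$ by the projection of index $j$. The $H_j$ are nef and big, and $\deg_q(f^n)=H_n^qH_0^{k-q}$. Shifting all the indices in an intersection number by 1 multiplies it by the topological degree $d_k$.

We recall some facts from arithmetic intersection theory, see \cite{BGS,Moriwaki,Yuan,Zhang}. Let $V$ be an irreducible $K$-subvariety of dimension $e$ of a product of projective spaces. Let $\Vc$ be its closure over the integers of $K$; for $V=X_n$ we write $\Xc_n$. The space $\Vc(\C)$ is a disjoint union indexed by the embeddings of $K$ in $\C$. Metrics and functions on it are assumed smooth and invariant under complex conjugation. A hermitian line bundle $\ov M$ on $\Vc$ is {\it nef} if its curvature is semi-positive and its degree on every integral curve of $\Vc$ is non-negative.

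Arithmetic intersection numbers are divided by $[K:\Q]$, and omitting the bars means restricting to $V$. For a real function $\psi$ on $\Vc(\C)$, let $\widehat\psi$ denote the trivial bundle with the metric $\|1\|=e^{-\psi}$. Then
$$\widehat\psi\cdot\ov M_1\cdots\ov M_e=\frac1{[K:\Q]}\int_{\Vc(\C)}\psi\,c_1(\ov M_1)\wedge\cdots\wedge c_1(\ov M_e).$$
The bundles $\ov H_j$ and $\widehat1$ are nef. We use the following three results.

\begin{itemize}
\item[(A)] Products of nef bundles are non-negative on effective cycles. If $\ov\Theta$ is a product of $e$ nef bundles and $s\neq0$ is a section of $\ov M$ on $\Vc$, then
$$0\leq\ov\Theta\cdot{\rm div}(s)\leq\ov M\cdot\ov\Theta+\deg(\Theta)\log\sup\|s\|.$$

\item[(B)] (Zhang \cite[Th. 5.2]{Zhang}) Let $\deg V$ and $h(V)$ be the geometric and arithmetic top self-intersections of $\mathcal O(1,\ldots,1)$. Let ${\rm ess}(V)$ be the infimum of the numbers $B$ such that the points of height at most $B$ are Zariski dense in $V$. Then
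$${\rm ess}(V)\deg V\leq h(V)\leq(e+1)\,{\rm ess}(V)\deg V.$$

\item[(C)] (Yuan \cite[Th. 2.2]{Yuan}) If $\ov M,\ov N$ are nef and $\ov M^{e+1}>(e+1)\ov M^e\cdot\ov N$, then some positive multiple of $\ov M-\ov N$ has a non-zero section on $\Vc$ of sup-norm at most 1.
\end{itemize}
Yuan's theorem is stated for ample bundles. The nef case follows by adding the same small ample $\Q$-bundle to $\ov M$ and $\ov N$.

The main estimate of this section bounds degrees and heights in the middle of an orbit by those at its two ends. Inequalities of this type go back to Xie \cite{Xie} and Matsuzawa--Wang \cite{MW}.

\begin{proposition}\label{prop_convex}
There is a dense Zariski open set $U_0\subset X$ such that
$$a_j\lesssim\theta^{\min(j,n-j)}(a_0+a_n)+a_*\quad\mbox{for }0\leq j\leq n,$$
with a uniform constant, in each of the following situations:
\begin{itemize}
\item[\rm(a)] $a_j=H_j\cdot\Theta$ and $a_*=0$, where $\Theta$ is a product of $k-1$ nef classes on $X_n$;
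\item[\rm(b)] $a_j=\ov H_j\cdot\ov\Theta$ and $a_*=\deg\Theta$, where $\ov\Theta$ is a product of $k$ nef bundles on $\Xc_n$;
\item[\rm(c)] $a_j=h(x_j)$ and $a_*=1$, where $x_0,\ldots,x_n\in U_0(\ov K)$.
\end{itemize}
\end{proposition}

We begin with an observation. Since $H_0$ and $H_1$ are big on $X_1$, for some integer $c$ suitable multiples of $cH_0-H_1$ and $cH_1-H_0$ have non-zero sections. After clearing denominators, these are defined on $\Xc_1$. Pull them back by the surjective projections $(x_j,x_{j+1}):\Xc_n\to\Xc_1$. Using (A) in case (b) and the product formula in case (c), we get
\begin{equation}\label{eq_step}
a_{j\pm1}\lesssim a_j+a_*
\end{equation}
in the three situations. Here $U_0$ is chosen disjoint from the images in $X$, under the birational projection, of the zero sets of the two sections.

We also need the exact order of growth of the dominant degree. For $p=1$, see \cite{BFJ,DF}, whose use of the Hodge index theorem we follow. See also \cite{Hu} for recent work on degree growth.

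\begin{lemma}\label{lemma_growth}
We have $\deg_p(f^n)\asymp d^n$. In particular, $(H_0+H_n)^k\asymp d^n$.
\end{lemma}
\proof
This is clear for $p=k$, so assume $p<k$. Put $D_n:=\deg_p(f^n)$ and
$$u_{i,j}:=H_{n+1}^iH_n^{p-i}H_1^jH_0^{k-p-j}\quad\mbox{for }0\leq i\leq p,\ 0\leq j\leq k-p.$$
By (\ref{eq_step}), $u_{i,j}\asymp D_n$. Fix $i<p$ and $j<k-p$, and consider the bilinear form
$$Q(\xi,\eta):=\xi\cdot\eta\cdot H_{n+1}^iH_n^{p-1-i}H_1^jH_0^{k-p-1-j}.$$
By (\ref{eq_step}) again, its values on pairs from $\{H_n,H_{n+1}\}$ are $\asymp\deg_{p+1}(f^n)$, and its values on pairs from $\{H_0,H_1\}$ are $\asymp\deg_{p-1}(f^n)$. All these values are positive and $O(\delta^n)$.

Choose $c_1,c_2$ so that $\xi:=H_{n+1}-c_1H_n$ and $\eta:=H_1-c_2H_n$ are $Q$-orthogonal to $H_0$. Then $c_1=u_{i+1,j}/u_{i,j}=O(1)$ and $c_2=O(\delta^n/D_n)$. So $Q(\xi,\xi)$ and $Q(\eta,\eta)$ are $O(\delta^n)$. By the Hodge index theorem, $Q$ is negative semi-definite on the orthogonal of $H_0$. The Cauchy--Schwarz inequality gives $Q(\xi,\eta)=O(\delta^n)$, and hence $Q(\xi,H_1)=O(\delta^n)$. This means that
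$$\frac{u_{i+1,j+1}\,u_{i,j}}{u_{i+1,j}\,u_{i,j+1}}=1+O(\delta^n/D_n).$$
The product of the left-hand sides over all $i,j$ is
$$\frac{u_{p,k-p}\,u_{0,0}}{u_{p,0}\,u_{0,k-p}}=\frac{D_n^2}{D_{n+1}D_{n-1}}.$$
Since $D_n^{1/n}\to d>\delta$, the second differences of $\log D_n$ decay exponentially. Therefore, $\log D_n-n\log d$ converges.
\endproof

\noindent{\bf Proof of Proposition \ref{prop_convex}.}
We use two forms of Siu's inequality for nef classes $M,N$. First, if $M^k>kM^{k-1}N$, then $M-N$ is big \cite[Th. 2.2.15]{Lazarsfeld}. Second, if $\Theta$ is a product of $k-q$ nef classes, then
$$(N^k)(M^q\Theta)\leq c_k\,(M^qN^{k-q})(N^q\Theta)$$
with $c_k$ depending only on $k$, see \cite{Dang}. Choose $\delta_0$ with $\max_{q\neq p}d_q<\delta_0<\delta$. The second inequality with $M=H_{2l}$ and $N=H_l$ gives
$$H_{2l}^qH_lH_0^{k-1-q}\lesssim\deg_q(f^l)\deg_{q+1}(f^l)\lesssim(d\delta_0)^l.$$
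Thus $(H_0+H_{2l})^{k-1}H_l\lesssim(\delta_0/d)^l(H_0+H_{2l})^k$. By the first inequality, we can fix $l$ so large that $H_0+H_{2l}-\lambda H_l$ is big, where $\lambda:=\lceil\theta^{-l}\rceil+2$. We argue as for (\ref{eq_step}), shrinking $U_0$, and obtain a constant $c$ such that
$$\lambda a_j\leq a_{j-l}+a_{j+l}+ca_*\quad\mbox{for }l\leq j\leq n-l.$$

Consider the integers of $[0,n]$ in one class modulo $l$. Let $j_-$ be the smallest and $j_+$ the largest of them. The sequence
$$a_j':=ca_*+\theta^{j-j_-}a_{j_-}+\theta^{j_+-j}a_{j_+}$$
satisfies the reverse inequality, and $a_{j_\pm}\leq a'_{j_\pm}$. As $\lambda>2$, the difference $a_j-a_j'$ cannot have a positive maximum. So $a_j\leq a'_j$. Finally, (\ref{eq_step}) gives $a_{j_\pm}\lesssim a_0+a_n+a_*$, and the estimate follows.
\hfill$\square$

\begin{corollary}\label{cor_bounded}
There is a constant $B_0$ such that, for every $n$, the points $x\in X(\ov K)$ with $h(x_j)\leq B_0$ for $0\leq j\leq n$ are Zariski dense in $X$.
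\end{corollary}
\proof
Let $\Gamma_n\subset X^2$ be the graph of $f^n$ and put $V:=\Gamma_n\times\Gamma_n$. We have $\deg V\asymp d^{2n}$ and ${\rm ess}(V)\leq2\,{\rm ess}(\Gamma_n)$. Let $W$ be the closure of the set of points $(x_0,x_n,x_n,x_{2n})$. It projects birationally onto $\Gamma_{2n}$, so $\deg W\gtrsim d^{2n}$ and ${\rm ess}(W)\geq{\rm ess}(\Gamma_{2n})$.

The variety $W$ is a component of the subset of $V$ where the two middle coordinates are equal. This subset is defined by a finite family of sections of $\mathcal O(1,\ldots,1)$ which is independent of $n$. We pass from $V$ to $W$ in $k$ steps. At each step, we cut with one of these sections which does not vanish identically and keep a component containing $W$. The degree does not increase, and (A) gives $h(W)\leq h(V)+O(\deg V)$. Together with (B), this yields
$${\rm ess}(\Gamma_{2n})\lesssim1+{\rm ess}(\Gamma_n).$$
So there is a constant $c$ with ${\rm ess}(\Gamma_n)<n^c$ when $n\geq4$ is a power of 2.

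For such $n$, the points with $x_0,\ldots,x_n\in U_0$ and $h(x_0)+h(x_n)\leq n^c$ are Zariski dense. By Proposition \ref{prop_convex}(c), they satisfy $h(x_j)\lesssim n^c\theta^{n/4}+1\lesssim1$ for $n/4\leq j\leq3n/4$. Their images by $f^{n/4}$ are Zariski dense, and $n$ is arbitrarily large.
\endproof

\section{Convergence towards the equilibrium measure}\label{section_measure}

For $x\in X(\ov K)$, let $[x]$ denote the uniform probability measure on the Galois orbit of $x$ over $K$. On $X_n$, with $n\geq1$, put
$$L:=H_0+H_n\quad\mbox{and}\quad\nu_n:=(\omega_0+\omega_n)^k/L^k.$$
Fix an integer $b\geq1$, on which the constants may now depend. A {\it test function of depth $l$ on $X_n$} is a function
$$\Phi=\Psi(x_{j_1},\ldots,x_{j_b})\quad\mbox{with}\quad l\leq j_1,\ldots,j_b\leq n-l,$$
where $\Psi$ is a smooth real function on $X^b$ with $\|\Psi\|_{\Cc^2}\leq1$. We also regard $\nu_n$ as a measure on $X$ and $\Phi$ as a function on a Zariski open subset of $X$. If $x_0,\ldots,x_n$ are defined, then $X_n\to X$ is an isomorphism over a neighbourhood of $x$. So a section $s$ on $X_n$ has a vanishing order $\ord_x(s)$.

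\begin{proposition}\label{prop_key}
There is a dense Zariski open set $U\subset X$ with the following property. For every test function $\Phi$ of depth $l$ on $X_n$, there are an integer $m\geq1$ and a non-zero section $s$ of $mL$, defined over $K$, such that
$$\big|\langle[x]-\nu_n,\Phi\rangle\big|\lesssim(1+B)\,\theta^{l/2}\Big(1+n\,\frac{\ord_x(s)}m\Big)$$
whenever $x_0,\ldots,x_n$ belong to $U(\ov K)$ and have height at most $B$.
\end{proposition}

The proof needs two lemmas. We may assume that $l$ is larger than any fixed constant, since otherwise the estimate is trivial. After subtracting a constant from $\Psi$ and dividing by 2, we may also assume that $\langle\nu_n,\Phi\rangle=0$.

Define a function $\phi$ on $\Xc_n(\C)$ as follows. It equals $\frac12[K:\Q]\Phi$ on the component given by the inclusion $K\subset\C$, it is extended by symmetry to the conjugate component, and it is zero on the others. Then $\widehat\phi\cdot\ov L^k=0$, and the height of $x$ with respect to $\widehat\phi$ is $\langle[x],\Phi\rangle$. Put $t:=\lfloor\theta^{-l/2}\rfloor$.

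\begin{lemma}\label{lemma_section}
There is a constant $\kappa$, independent of $n,l,\Phi$, such that some multiple $m\ov L$ with $m\geq1$ has a non-zero section $s$ on $\Xc_n$ with $\|s\|\leq e^{m(t\phi+\kappa)}$ on $\Xc_n(\C)$.
\end{lemma}
\proof
Put $\ov M:=c(\ov H_{j_1}+\cdots+\ov H_{j_b}+\widehat1)$. For a fixed large integer $c$, both $\ov M+\widehat\phi$ and $\ov M-\widehat\phi$ are nef. Parts (a) and (b) of Proposition \ref{prop_convex} give, by induction on $i\geq1$,
\begin{equation}\label{eq_mixed}
L^{k-i}M^i\lesssim\theta^{il}L^k\quad\mbox{and}\quad\ov L^{k+1-i}\ov M^i\lesssim\theta^{il}\,\ov L^{k+1}+\theta^{(i-1)l}L^k.
\end{equation}
Consider the nef bundles $\ov N_\kappa:=\ov L+t(\ov M+\widehat\phi)+\kappa\widehat1$, $\kappa\geq0$, and the numbers
$$I_\kappa:=\ov N_\kappa^{k+1}-(k+1)\,\ov N_\kappa^k\cdot t\ov M.$$
Expand $I_0$ in powers of $t$. The linear term vanishes because $\widehat\phi\cdot\ov L^k=0$. In a product of nef bundles, replacing $\ov M+\widehat\phi$ by $2\ov M$ does not decrease the value. So, for some constants $c',c''$,
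$$I_0\geq\ov L^{k+1}-c'\sum_{i=2}^{k+1}t^i\,\ov L^{k+1-i}\ov M^i\geq(1-c''\theta^l)\,\ov L^{k+1}-c''L^k\geq-c''L^k.$$
Here we used (\ref{eq_mixed}), $t\leq\theta^{-l/2}$ and the fact that $l$ is large. For the same reasons,
$$I_\kappa-I_0=(k+1)\kappa\big[(L+tM)^k-k(L+tM)^{k-1}tM\big]\geq\kappa L^k.$$
Thus $I_\kappa>0$ for $\kappa>c''$. We conclude by applying (C) to $\ov N_\kappa-t\ov M=\ov L+t\widehat\phi+\kappa\widehat1$.
\endproof

The second lemma is a version with parameters of Eisenstein's theorem on algebraic power series. Let $w_1,\ldots,w_a$ be the coordinates of a standard affine chart of $\P$ which meets $X$. Choose $k$ of them, $z=(z_1,\ldots,z_k)$, which are algebraically independent on $X$. Let $U$ be a dense open set on which $f$, the $w_i$ and the $w_i\circ f$ are regular, and $z$ is \'etale. For $x\in U$ and a function $w$ regular at $x$, denote by $w_x(\zeta)$ its Taylor series in $\zeta:=z-z(x)$.

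Below, $v$ runs over the places of a number field $K'\supset K$ over which $x$ is defined. Sums over $v$ carry the weights $[K'_v:\Q_v]/[K':\Q]$, and $|\zeta|_v$ is the maximum norm on $\C_v^k$.

\begin{lemma}\label{lemma_radius}
After shrinking $U$, we can associate to every $x\in U(\ov K)$ numbers $R_v(x)\geq1$, almost all equal to $1$, with $\sum_v\log R_v(x)\lesssim1+h(x)$ and with the following property. If $w$ is one of the $w_i$ or $w_i\circ f$, then $w_x$ converges for $|\zeta|_v<1/R_v(x)$ and satisfies there
$$|w_x(\zeta)-w(x)|_v\leq R_v(x)|\zeta|_v.$$
\end{lemma}
\proof
It suffices to treat one function $w$. It satisfies a polynomial equation $P(z,w)=0$ over $K$ with $\partial P/\partial w\not\equiv0$ on $X$. Shrink $U$ so that this derivative has no zero. Then $\eta:=w_x(\zeta)-w(x)$ solves an equation with finitely many terms
$$\eta=\sum_{2|\alpha|+j\geq2}g_{\alpha,j}(x)\,\zeta^\alpha\eta^j,$$
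where the $g_{\alpha,j}$ are fixed regular functions on $U$.

By induction on $|\gamma|$, the coefficient of $\zeta^\gamma$ in $\eta$ is a polynomial of degree at most $2|\gamma|-1$ in the $g_{\alpha,j}(x)$, with non-negative integer coefficients. The sum of these integers is at most $c^{|\gamma|}$ for some $c\geq1$. To see this, apply the holomorphic implicit function theorem to the equation in which all the $g_{\alpha,j}$ are replaced by 1. So we can take
$$R_v(x):=c_v\max\big(1,\max_{\alpha,j}|g_{\alpha,j}(x)|_v\big)^2,$$
with $c_v=1$ at finite places and $c_v=2kc$ at infinite places. The bound on the sum holds because $g_{\alpha,j}(x)$ has height $O(1+h(x))$.
\endproof

\noindent{\bf Proof of Proposition \ref{prop_key}.}
Let $U$ be any open set as in Lemma \ref{lemma_radius} and let $s$ be given by Lemma \ref{lemma_section}. Put $\epsilon_v:=1$ at finite places, $\epsilon_v:=1/t$ at infinite places, and
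$$\rho_v:=\epsilon_v\prod_{j=0}^nR_v(x_j)^{-1}.$$
These radii may be exponentially small, but only their logarithms will appear. Since $\log t\lesssim n$, we have
\begin{equation}\label{eq_radius}
\sum_v\log(1/\rho_v)\lesssim n(1+B).
\end{equation}
Compose the series of Lemma \ref{lemma_radius} along the orbit. We find that the Taylor series at $x$ of all the $w_i\circ f^j$, $0\leq j\leq n$, converge on the polydisc $D_v:=\{|\zeta|_v<\rho_v\}$. Moreover, they differ there from their values at 0 by less than $\epsilon_v$. They define an analytic map $D_v\to X_n(\C_v)$.

Let $\sigma$ be the monomial section of $L$ which trivializes it on our affine chart. We have $-\sum_v\log\|\sigma(x)\|_v=h(x_0)+h(x_n)$. The function $u:=s/\sigma^m$ is a polynomial in the $w_i\circ f^j$, so it is analytic on $D_v$. At a finite place, $\|\sigma\|_v$ is constant on $D_v$ and $\|s\|_v\leq1$. Hence
$$\log\sup_{D_v}|u|_v\leq-m\log\|\sigma(x)\|_v.$$
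At an infinite place, $\log\|\sigma\|_v$ and $t\phi$ have bounded oscillation on $D_v$, by the choice of $\epsilon_v$. If $x^v$ denotes the corresponding conjugate of $x$, we get
$$\log\sup_{D_v}|u|_v\leq m\big(-\log\|\sigma(x)\|_v+t\phi(x^v)+O(1)\big).$$

The series $u_x$ has a non-zero coefficient $\xi\in K'$ of order $\ord_x(s)$. At every place, Cauchy's inequality gives
$$\log|\xi|_v\leq\ord_x(s)\log(1/\rho_v)+\log\sup_{D_v}|u|_v.$$
We sum over $v$, and use the product formula and (\ref{eq_radius}). This gives
$$-t\,\langle[x],\Phi\rangle\lesssim(1+B)\Big(1+n\,\frac{\ord_x(s)}m\Big).$$
The same argument for $-\Phi$ gives the opposite bound, with a section $s'$ of some $m'L$. The section $s^{m'}(s')^m$ of $2mm'L$ has the required property.
\hfill$\square$

\medskip

We now construct $\mu$. A sequence $(y^{(i)})$ in $X(\ov K)$ is {\it generic} if every proper Zariski closed subset defined over $\ov K$ contains only finitely many of its terms. We call it {\it admissible} if it is generic and there is a constant $B$ with the following property: for each $l$ and all large $i$, we can write $y^{(i)}=x_l$ with $h(x_j)\leq B$ for $0\leq j\leq2l$. For fixed $l$ and $j$, these points $x_j$ also form a generic sequence, because $f$ is dominant. There are only countably many closed sets to avoid, so Corollary \ref{cor_bounded} provides an admissible sequence with $B=B_0$.

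We will also use the map $F:=(f,\ldots,f)$ on $X^r$. The number $\deg_q(F^n)$ is a combination, with fixed positive coefficients, of the products $\prod_i\deg_{q_i}(f^n)$ with $\sum q_i=q$. So $F$ is cohomologically hyperbolic, and all the above applies to it with the same $\theta$. Its variety of orbits is $(X_n)^r$, and the analogue of $\nu_n$ is $\nu_n^{\otimes r}$. Lemma \ref{lemma_radius} holds for $F$ on $U^r$, with the products of the numbers $R_v$ of the coordinates. Therefore, {\it Proposition \ref{prop_key} holds for $F$ with the open set $U^r$.}

\begin{proposition}\label{prop_measure}
There is an invariant probability measure $\mu$, with no mass on proper algebraic subsets of $X$, such that $[y^{(i)}]\to\mu$ for every admissible sequence. For every test function $\Phi$ of depth $l$ on $X_n$, we have
\begin{equation}\label{eq_speed}
|\langle\mu-\nu_n,\Phi\rangle|\lesssim\theta^{l/2}.
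\end{equation}
The measure associated in this way to $F$ is $\mu^{\otimes r}$.
\end{proposition}
\proof
Let $\varphi$ be smooth with $\|\varphi\|_{\Cc^2}\leq1$. Apply Proposition \ref{prop_key} to $n=2l$, $\Phi=\varphi(x_l)$ and the points $x$ in the definition of an admissible sequence. For large $i$, the points $x_0,\ldots,x_{2l}$ are in $U$ and $s(x)\neq0$. Hence
$$\limsup_{i\to\infty}\big|\langle[y^{(i)}]-(f^l)_*\nu_{2l},\varphi\rangle\big|\lesssim(1+B)\theta^{l/2}.$$
So $(f^l)_*\nu_{2l}$ and $[y^{(i)}]$ converge to a common limit $\mu$. For $F$, this limit is $\mu^{\otimes r}$.

Let $P$ be a non-zero section on $\Xc_0$ of a positive multiple of $H$. The product formula shows that $\langle[y],\log\|P\|\rangle\geq-c_P(1+h(y))$ if $P(y)\neq0$. Since $\log\|P\|$ is upper semi-continuous, it is $\mu$-integrable. So $\mu$ has no mass on proper algebraic subsets defined over $K$.

In particular, the iterates of $f$ are continuous $\mu$-almost everywhere. Thus $[f(y^{(i)})]=f_*[y^{(i)}]$ converges to $f_*\mu$. As $(f(y^{(i)}))$ is also admissible, $\mu$ is invariant. In the same way, $\langle[y^{(i)}],\Phi\rangle\to\langle\mu,\Phi\rangle$ for every test function $\Phi$. So (\ref{eq_speed}) follows from Proposition \ref{prop_key} with $x=y^{(i)}$ and $B=B_0$.

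Finally, suppose that $\mu$ charges the zero set of a non-zero complex section of a multiple of $H$. Let $P_1,\ldots,P_r$ be a basis over $K$ of the sections of this bundle. Then $\mu^{\otimes r}$ charges $\{\det(P_i(x^j))=0\}$, which is a proper algebraic subset of $X^r$ defined over $K$. This contradicts what we have just proved, applied to $F$.
\endproof

By Lemma \ref{lemma_growth}, the difference between $\nu_n$ and $\omega_n^p\wedge\omega_0^{k-p}/\deg_p(f^n)$ has mass $O(\theta^n)$. So (\ref{eq_speed}), applied to $\varphi(x_l)$ on $X_{l+n}$, proves the first assertion of Theorem \ref{th_main}.

\section{Exponential mixing}\label{section_mixing}

Fix $r\geq2$, on which the constants may now depend. Consider integers $n\geq1$ and $0\leq n_1<\cdots<n_r$ such that
\begin{equation}\label{eq_gap}
n_{i+1}-n_i\geq n\quad\mbox{for }1\leq i<r.
\end{equation}
Put $\iota(x):=(x_{n_1},\ldots,x_{n_r})$ and let $Z\subset X^r$ be the Zariski closure of the image of $\iota$. The correlations are integrals against the measure $\iota_*\mu$, which is carried by $Z$.

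\begin{proposition}\label{prop_mixing}
Assume (\ref{eq_gap}). If $\Phi$ is a test function for $F$ of depth $l$ on $(X_n)^r$, then
$$|\langle\iota_*\mu-\mu^{\otimes r},\Phi\rangle|\lesssim n\theta^{l/2}.$$
If the function $\Psi$ which defines $\Phi$ only satisfies $\|\Psi\|_{\Cc^\beta}\leq1$, the bound is $O(n\theta^{\beta l/4})$.
\end{proposition}

We first bound the vanishing order along $Z$. An upper index $(i)$ refers to the $i$-th factor of a product. Put $L_F:=\sum_i(H_0^{(i)}+H_n^{(i)})$. For a section $s$ on $(X_n)^r$, let $\ord_Z(s)$ be the value of $\ord_y(s)$ for $y$ in a suitable dense Zariski open subset of $Z$.

\begin{lemma}\label{lemma_zero}
Assume (\ref{eq_gap}). Then every non-zero section $s$ of $mL_F$ on $(X_n)^r$ satisfies $\ord_Z(s)\lesssim m$.
\end{lemma}
\proof
Translating all the $n_i$ does not change $Z$, so assume $n_1=0$. Put $l_i:=n_{i+1}-n_i$ for $i<r$, $l_r:=n$ and $N:=\sum l_i$. Consider the variety
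$$W:=X_{l_1}\times\cdots\times X_{l_r}$$
of $r$ independent pieces of orbits, with the nef line bundle
$$M:=\sum_i\big(H_0^{(i)}+H_{l_i}^{(i)}\big).$$
Since $l_i\geq n$, truncating the pieces defines a birational morphism $W\to(X_n)^r$. We pull back $s$ and $L_F$ to $W$.

Let $W'\subset W$ be the open set where the pieces are true orbits. The initial points identify it with an open subset of $X^r$. Let $\mathcal I$ be the ideal sheaf on $W$ which expresses that the last point of each piece is the first point of the next one. The diagonal of $X\times X$ is cut out, as a scheme, by sections of $H\boxtimes H$. So $\mathcal I\otimes M$ is globally generated.

On $W'$, the equations read $x^{i+1}=f^{l_i}(x^i)$, where $x^i$ is the initial point of the $i$-th piece. They define a smooth subvariety $Z'$ of codimension $e:=(r-1)k$, which is a dense open subset of $Z$. Its closure $\ov{Z'}$ in $W$ is isomorphic to $X_N$, by concatenation of the pieces. By Lemma \ref{lemma_growth},
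\begin{equation}\label{eq_lower}
M^k\cdot\ov{Z'}\geq(H_0+H_N)^k\gtrsim d^N.
\end{equation}

Blow up $\mathcal I$ and let $E$ be the exceptional Cartier divisor. Then $M-E$ is nef. Let $E'$ be the component of $E$ which dominates $Z'$. Over $Z'$ it is a $\P^{e-1}$-bundle, and $M-E$ restricts to $\mathcal O(1)$ on the fibers. So
$$E'\cdot M^k(M-E)^{e-1}=M^k\cdot\ov{Z'}.$$
The pull-back of $s$ vanishes to order $\ord_Z(s)$ along $E'$. Since $L_F$, $M$ and $M-E$ are nef and $E$ is effective, we obtain
$$\ord_Z(s)\,\big(M^k\cdot\ov{Z'}\big)\leq m\,L_F\cdot M^k(M-E)^{e-1}\leq m\,L_F\cdot M^{rk-1}.$$

Expand the last number on the product $W$. On the factor $X_{l_i}$, Proposition \ref{prop_convex}(a) and Lemma \ref{lemma_growth} give
$$(H_0+H_n)(H_0+H_{l_i})^{k-1}\lesssim(H_0+H_{l_i})^k\lesssim d^{l_i}.$$
Hence $L_F\cdot M^{rk-1}\lesssim d^N$. We conclude by (\ref{eq_lower}).
\endproof

\noindent{\bf Proof of Proposition \ref{prop_mixing}.}
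Let $s$ be the section of $mL_F$ given by Proposition \ref{prop_key} for $F$ and $\Phi$. Let $(y^{(i)})$ be an admissible sequence in $X$ with $B=B_0$. For large $i$, the point $\iota(y^{(i)})$ and its first $n$ images by $F$ belong to $U^r$ and have height at most $rB_0$. Moreover, the sequence $\iota(y^{(i)})$ is generic in $Z$. So for large $i$, the order of $s$ at $\iota(y^{(i)})$ is $\ord_Z(s)$, which is $O(m)$ by Lemma \ref{lemma_zero}. Proposition \ref{prop_key} gives
$$\big|\langle[y^{(i)}],\Phi\circ\iota\rangle-\langle\nu_n^{\otimes r},\Phi\rangle\big|\lesssim n\theta^{l/2}.$$
The bounded function $\Phi\circ\iota$ is continuous $\mu$-almost everywhere. So the first term tends to $\langle\iota_*\mu,\Phi\rangle$. By (\ref{eq_speed}) for $F$, the second term is $\langle\mu^{\otimes r},\Phi\rangle+O(\theta^{l/2})$. This proves the first estimate.

For fixed times, $\langle\iota_*\mu-\mu^{\otimes r},\Phi\rangle$ is a linear form in $\Psi$. Its norm is at most 2 on $\Cc^0$ and, by approximation, $O(n\theta^{l/2})$ on $\Cc^2$. Interpolation between these two spaces gives the second estimate.
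\hfill$\square$

\medskip

\noindent{\bf End of the proof of Theorem \ref{th_main}.}
Apply Proposition \ref{prop_mixing} with $n:=\tau$, $l:=\lfloor\tau/2\rfloor$ and $\Phi:=\Psi\circ F^l$. Since $\mu$ is invariant, the left-hand side in the theorem is
$$O\big(\|\Psi\|_{\Cc^\beta}\,\tau\,\theta^{\beta\tau/8}\big).$$
The factor $\tau$ disappears if we start with a slightly smaller $\delta$.
\hfill$\square$

\medskip

\noindent{\bf Proof of Corollary \ref{cor_clt}.}
We use the method of cumulants, as in Bj\"orklund--Gorodnik \cite{BG}. Their theorem does not apply directly, because $\varphi\circ f^j$ is in general discontinuous. Test functions depending on several times remove this difficulty.

Fix $b\geq2$ and consider times $t_1\leq\cdots\leq t_b$ with $T:=t_b-t_1$ large. The largest of the $b-1$ gaps $t_{j+1}-t_j$ is a number $G\geq T/b$. Among the $b$ intervals
$$\big(G(6b)^{-i-1},\,G(6b)^{-i}\big],\quad1\leq i\leq b,$$
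there is one, say $(u,6bu]$, which contains no gap. Put $l:=\lceil bu\rceil$. Then $l\asymp T$ and $3l\leq6bu$. Cut the sequence $(t_j)$ at the gaps larger than $6bu$. We get $r$ groups, with $2\leq r\leq b$, each of diameter at most $l$. Their first elements $n_1,\ldots,n_r$ satisfy (\ref{eq_gap}) with $n=3l$.

Let $J\subset\{1,\ldots,b\}$ and let $i(j)$ be the index of the group of $t_j$. Apply Proposition \ref{prop_mixing} to
$$\Phi(x^1,\ldots,x^r):=\prod_{j\in J}\varphi\big(f^{\,l+t_j-n_{i(j)}}(x^{i(j)})\big),$$
which involves only times in $[l,2l]$. We find that $\langle\mu,\prod_{j\in J}\varphi\circ f^{t_j}\rangle$ equals the product of the corresponding moments of the groups, up to an error $O(e^{-cT})$ with $c>0$.

The joint cumulant of $\varphi\circ f^{t_1},\ldots,\varphi\circ f^{t_b}$ is a polynomial in these moments, and it vanishes for independent groups. It is therefore $O(e^{-cT})$. There are $O(N(T+1)^{b-1})$ tuples in $[0,N)^b$ of diameter $T$. So the $b$-th cumulant of $S_N:=\sum_{j<N}\varphi\circ f^j$ is $O(N)$. Hence the cumulants of order $b\geq3$ of $S_N/\sqrt N$ tend to 0. Its variance tends to $\sigma^2$ by Theorem \ref{th_main}. The method of moments gives the result.
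\hfill$\square$

\begin{remark}\rm
Let $x$ be an algebraic periodic point whose orbit lies in $U_0$. Apply Proposition \ref{prop_convex}(c) with $n=2j$, where $j$ is a large multiple of the period. It shows that $h(x)$ is bounded independently of $x$. So every generic sequence of such points is admissible, and their Galois orbits are equidistributed with respect to $\mu$. Note also that admissibility does not depend on the embedding of $X$, so neither does $\mu$.
\end{remark}

\end{document}
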